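\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\phi}{\varphi}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}

\begin{document}
\title{Absence of roughening for\\ tree-valued random surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a random surface over $\Z^2$ with values in a regular tree of
degree at least three is localized when its edge weight is the $s$-step
random walk kernel, for every odd $s$. Thus, unlike integer-valued surfaces,
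these surfaces stay rigid at arbitrarily high temperatures. The case $s=1$ is
the uniformly random graph homomorphism from $\Z^2$ to the tree.
\end{abstract}
\maketitle

\section{Introduction}

Fix an integer $k\ge 3$ and an odd integer $s\ge 1$. Let $(T,d)$ be the
$k$-regular tree with its graph metric, and fix a vertex $v\in T$. Let $G$ be
the plane graph obtained by dividing each edge of $\Z^2$ into $s$ equal
edges. Both graphs are bipartite. We call the classes of $0\in G$ and $v\in T$
even, and consider only graph homomorphisms $\phi:G\to T$ that preserve
parity. Since $s$ is odd, a unit translation exchanges the two classes of $G$.

For a bounded set $\Lambda\subseteq\R^2$, let $\P_\Lambda$ be the uniform
measure on homomorphisms that equal $v$ at all even vertices outside
$\Lambda$. (An odd vertex with no neighbor in $\Lambda$ receives an
independent uniform neighbor of $v$.) Away from the boundary, $\phi|_{\Z^2}$
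is the nearest-neighbor random surface with weight
$$
\prod_{xy\in E(\Z^2)}p_s\big(\phi(x),\phi(y)\big),
$$
where $p_s$ is the $s$-step kernel of simple random walk on $T$. So $s$ acts
as a temperature. An {\bf excursion} is a connected component of
$\{\phi\neq v\}$. The model is {\bf localized} if $d(v,\phi(0))$ remains tight
as $\Lambda$ grows. We prove that this is always the case.

\begin{theorem}\label{thm:main}
For every $k\ge3$, every odd $s\ge 1$ and every $\theta\in(0,1)$ there is
$C<\infty$ such that for all bounded $\Lambda$, all vertices $x$ and all
$r\ge1$,
$$
\P_\Lambda\big(x\text{ lies in an excursion of diameter at least }r\big)
\le Ce^{-r^\theta}.
$$
In particular, every moment of $d(v,\phi(x))$ is bounded uniformly in
$\Lambda$ and $x$.
\end{theorem}

The assumption $k\ge3$ is necessary. For $T=\Z$ and $s=1$ the surface is
delocalized~\cite{CPST}, with logarithmic variance~\cite{DHLRR}. More
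generally, integer-valued surfaces are expected to be rough at high
temperature, as was proved for the standard examples in~\cite{FS}.

For homomorphisms into regular trees, a variational principle was obtained
in~\cite{MT}, and strict convexity of the surface tension in~\cite{LT}. These
results concern the macroscopic shape and do not decide whether the surface is
localized. When $s=1$ the model can also be written as two Potts models with
non-crossing interfaces, of the type studied in~\cite{Lis}. That description
depends on the faces of $G$ being quadrilaterals, and it is lost when $s>1$.

\subsection{Background on trees and loop models}

Lipschitz functions from the triangular lattice to the $n$-regular tree are
described by the loop $O(n)$ model; see~\cite{PS}. The phase diagram predicted
in~\cite{Nie} has macroscopic loops only when $n\le 2$, and their absence was
proved for all sufficiently large $n$ in~\cite{DPSS}. This suggests that any
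branching of the target should remove the rough phase. Theorem~\ref{thm:main}
confirms this for the models above. No parameter is assumed to be large or
small, and when $s$ is large the weight $p_s$ allows neighboring values to be
far apart.

\subsection{An infrared bound and a renormalization inequality}

Write $\Lambda_n=(-n,n)^2$. There are two steps. The first shows that the
surface moves away from $v$ slowly.

\begin{theorem}\label{thm:slow}
There is $C=C(k,s)$ such that $\E_{\Lambda_n}d(v,\phi(x))\le C(\log n)^{2/3}$
for all $n\ge2$ and all $x$.
\end{theorem}

The second step is a finite-size criterion. Set $b\eqdef4s$, $R\eqdef 30b$ and
$$
a(n)\eqdef\P_{\Lambda_{Rn}}\big(\{\phi\ne v\}\text{ contains a cycle in }
\Lambda_{4n}\text{ that surrounds }\Lambda_n\big).
$$

\begin{theorem}\label{thm:renorm}
There is $A=A(k,s)$ such that for every integer $M\ge2$ and all sufficiently
large $n$ we have $a(Mn)^A\le C(k,s,M)\,a(n)^M$.
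\end{theorem}

If $a(n)$ stayed bounded away from zero, the surface would take about one step
in $T$ per scale. Random walk on $T$ has positive speed, so this would
contradict Theorem~\ref{thm:slow}. This is the only use of $k\ge3$. Hence
$a(n)$ is small at some scale, and Theorem~\ref{thm:renorm} makes it decay
rapidly.

Theorem~\ref{thm:slow} is proved in Section~\ref{sec:slow}. It combines
reflection positivity~\cite{FSS}, used in the axial and diagonal directions as
in the spectral estimates of~\cite{AD}, with the Hilbert space embeddings of
trees from~\cite{Bou,GK}. See~\cite{OAI} for a recent use of reflection
positivity for integer-valued heights.

Theorem~\ref{thm:renorm} occupies Sections~\ref{sec:flat}--\ref{sec:renorm}.
Inequalities of this kind, and their proof by pushing boundary conditions,
originate in~\cite{DST,DT}. They were adapted to integer-valued heights
in~\cite{DHLRR,GM,Lam,Kar}, and we follow~\cite{GM,Kar} in working on
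cylinders. Those results do not cover trees. Our substitute for their
symmetric domain arguments is Lemma~\ref{lem:glue}, which compares a domain
with a copy of itself laid across it. We also use the crossing theorem
of~\cite{KT}, quoted below as Theorem~\ref{thm:KT}.

\subsection{Some open questions}

\begin{question}
Is the decay in Theorem~\ref{thm:main} exponential?
\end{question}

\begin{question}
Are uniformly random $L$-Lipschitz maps from $\Z^2$ to $T$ localized for every
$L$? The proof of Lemma~\ref{lem:fkg} does not apply to them.
\end{question}

\section{Monotonicity}\label{sec:mono}

Constants $c,C>0$ may depend on $k$ and $s$; other dependence is indicated.
Estimates are asserted only when the lengths involved are large in terms of
the fixed parameters. We suppress rounding where there is room of the order of
these lengths.

We will use uniform homomorphisms on other bipartite graphs, with some
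vertices {\bf pinned} to prescribed values. All but finitely many vertices
will be pinned or have only pinned neighbors, so these are finite systems. A
pinning is {\bf flat} if it uses a single value. For $u\in T$ write
$\rho_u=d(u,\phi(\cdot))$.

The next lemma is the tree version of the FKG inequality for the absolute
value of a homomorphism to $\Z$~\cite{BHM}; compare~\cite{LT}. Let $v'$ be a
neighbor of $v$. A pinning is {\bf two-valued} if even pins have the value $v$
and odd pins have the value $v'$.

\begin{lemma}\label{lem:fkg}
Suppose that all pinned values lie on a geodesic ray starting at $u$.
\begin{enumerate}
\item Root $T$ at $u$. On each component of $\{\rho_u\ge j\}$, $j\ge 1$, the
ancestor of $\phi$ at depth $j$ is constant. Given $\rho_u$, the components
without pins choose it uniformly and independently among the children of their
ancestor at depth $j-1$.
\item The law of $\rho_u$ is positively associated. It decreases
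stochastically if further vertices are pinned to $u$, or if pinned values are
moved along the ray towards $u$. This remains true after reweighting by
$\exp(-m\sum_x\rho_u(x))$.
\item Suppose that the pinning is two-valued. Let $F$ be a subgraph, and let
$B$ be a set of vertices of $F$ containing those that are pinned or meet an
edge outside $F$. Condition on $\rho_v$ on $B$ and outside $F$, with
$\rho_v\le1$ on $B$. Then $\rho_v|_F$ is dominated by its law on the graph $F$
with the two-valued pinning of $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $A_j=\{\rho_u\ge j\}$. Given $\rho_u$, a homomorphism is the same thing as
a system of choices as in (1), with the choice forced on components containing
a pin. This proves (1), and shows that $\rho_u$ has weight
$$
k^{\kappa(A_1)}\prod_{j\ge2}(k-1)^{\kappa(A_j)},
$$
where $\kappa$ counts components without pins. Join all pins to one extra
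vertex. Then $\kappa(A)=\beta(A)+|A\smallsetminus\{\text{pins}\}|-e(A)$. Here
$e(A)$ counts the edges inside $A$, and $\beta(A)$ is the dimension of the
cycle space of the graph induced on $A$ and the extra vertex. The function
$\beta$ is supermodular. An edge lies in $A_j$ exactly when its endpoint with
$\rho_u\not\equiv j\pmod 2$ does, so $e(A_j)$ is a sum of single-site terms.
The weight is therefore log-supermodular, jointly in the pinned and unpinned
depths. Part (2) follows from~\cite{FKG,Hol}.

In (3), the density of the first law with respect to the second is
proportional to $k^{\kappa'}$, where $\kappa'$ counts the components of $A_1$
in the whole graph that meet $B$ and contain no original pin. This is a
decreasing function, so (2) applies.
\end{proof}

We refer to part (2) as monotonicity or FKG. To {\bf explore
$\{\phi\ne u\}$ from a set $S$} is to reveal the components of
$\{\phi\neq u\}$ that meet $S$. The conditional law of the rest is again given
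by a pinning: discard the old pins in these components, and pin to $u$ every
vertex of the parity of $u$ that lies in $S$, in these components, or next to
them.

For a two-valued pinning, let $\cC$ be the union of the components of
$\{\phi\ne v\}$ that contain a pin. Define $\cC'$ in the same way using $v'$.
The values of $\phi$ on $\cC$ and on $\cC'$ lie on opposite sides of the edge
$vv'$, so $\cC\cap\cC'=\emptyset$. Moreover, $\cC$ is increasing in $\rho_v$
and $\cC'$ is increasing in $\rho_{v'}$.

\begin{lemma}\label{lem:glue}
Let $F_1,F_2$ be graphs with two-valued pinnings and a common subgraph
$\Omega$. Assume that each vertex of $\Omega$ is of one of three types:
\begin{enumerate}
\item[(a)] unpinned in both graphs, with all its edges in $\Omega$;
\item[(b)] even, and pinned in $F_1$ only;
\item[(c)] odd, and pinned in $F_2$ only.
\end{enumerate}
Then the two random homomorphisms can be coupled so that no vertex of $\Omega$
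belongs to both $\cC(\phi_1)$ and $\cC'(\phi_2)$.
\end{lemma}

\begin{proof}
At each vertex of type (b), move the edges of $F_1\smallsetminus\Omega$ to a
new pinned copy of that vertex. Do the same for type (c) and $F_2$. Glue the
resulting graphs along $\Omega$, and leave $\Omega$ unpinned. Let $\phi$ be
uniform on the glued graph; components without pins can be ignored. Pinning
the vertices of type (b) to $v$ recovers the law of $\phi_1$ on $F_1$. By
monotonicity we can couple so that $\cC(\phi_1)\subseteq\cC(\phi)$. In the
same way we can arrange that $\cC'(\phi_2)\subseteq\cC'(\phi)$.
\end{proof}

Finally, we fix some planar language. Join the center of each face of $G$ to
the $4s$ vertices of that face. These {\bf radial} segments cut the plane into
{\bf diamonds}, one around each edge of $G$. A {\bf $u$-path} or {\bf
$u$-circuit} is a path or cycle of radial segments such that $\phi=u$ at all
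vertices of $G$ on it. A path of $G$ in $\{\phi\ne u\}$ cannot meet a
$u$-path. Conversely, let $C$ be a union of components of $\{\phi\ne u\}$, and
let $\widehat C$ be the union of the diamonds of the edges that meet $C$. Then
$\partial\widehat C$ consists of $u$-paths.

Values around a face differ by at most $2s<b$. Hence a $u$-path and a
$u'$-path are disjoint if $d(u,u')\ge b$. Also, a $u$-circuit is followed,
within distance $2$, by a closed walk in $G$ whose values are within $2s$ of
$u$. We call this walk its {\bf companion}.

Let $G_w$ be the cylinder obtained from $G$ by identifying $(x,y)$ with
$(x+w,y)$, where $w$ is always a multiple of $80$. Let $\P_{w,h}$ be the
measure on $G_w$ with the even vertices outside $\{0<y<h\}$ pinned to $v$.
Non-contractible cycles and circuits are called {\bf winding}. By a unit
translation, all statements hold equally with the parities exchanged.

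\section{Proof of Theorem~\ref{thm:slow}}\label{sec:slow}

In this section $\rho=\rho_v$. For $m\in(0,1/2)$, let $\mu_{m,\Lambda}$ be
$\P_\Lambda$ reweighted by $\exp(-m\sum_x\rho(x))$, with the deterministic
terms omitted.

\begin{lemma}\label{lem:mass}
As $\Lambda\uparrow\R^2$, the measures $\mu_{m,\Lambda}$ converge to a measure
$\mu_m$ that is invariant under all parity-preserving symmetries of $G$. If
$n=\lceil m^{-2}\rceil$, then
$$
\E_{\mu_m}\rho(0)\le C(1+D),\qquad\text{where}\quad
D\eqdef\max_{x\in\Lambda_{n+1}}\E_{\mu_m}d(\phi(0),\phi(x)).
$$
\end{lemma}

\begin{proof}
Let $Q=[-n,n)^2$, with its even vertices outside $\Lambda_{n-2}$ pinned to
$v$. Let $Z$ be the sum of $\exp(-m\sum_Q\rho)$ over homomorphisms of $Q$, and
let $t(x)$ be the graph distance from $x$ to the pins. Tile a large square by
$J$ translates $z+Q$, $z\in 2n\Z^2$, and pin only the even vertices within
distance $2$ of the boundary of that square. Let $\phi$ be a sample of the
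reweighted measure there. Its partition function is at least $Z^J$. Writing
$H$ for entropy, this says that
\begin{equation}\label{eq:free}
H(\phi)-m\sum_x\E\rho(x)\ge J\log Z.
\end{equation}

For $x\in z+Q$ put $d_x=d(\phi(z),\phi(x))$ and $t_x=t(x-z)$. Apply to
$\phi|_{z+Q}$ an automorphism of $T$, depending only on $\phi(z)$, that sends
$\phi(z)$ to $v$. Then replace the value at $x$ by its ancestor at depth
$\min\{d_x,t_x\}$. The result $\psi_z$ is one of the homomorphisms counted by
$Z$, so
$$
H(\psi_z)\le\log Z+m\sum_{x\in z+Q}\E d_x.
$$
The set $\{x:d_x\ge t_x\}$ can be read off from the $\psi_z$. We can recover
$\phi$ from the $\psi_z$, the values of $\phi$ on the horizontal lines through
the centers $z$, and one choice among $k$ for each $x$ in this set. Hence
\eqref{eq:free} and Markov's inequality give
\begin{equation}\label{eq:blocks}
m\sum_x\E\rho(x)\le CnJ+\sum_x\Big(m+\frac C{1+t_x}\Big)(1+\E d_x).
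\end{equation}

Since $d_x\le Cn$, the average of $\E\rho(x)$ is bounded uniformly in $J$. By
monotonicity, $\rho$ increases stochastically with $\Lambda$ to an integrable
limit that does not depend on the exhaustion. In a monotone coupling, the
partition of any finite set by the components of $\{\rho\ge j\}$ stabilizes.
So $\phi$ converges in law, by Lemma~\ref{lem:fkg}(1), and the limit has the
stated symmetries.

Now divide \eqref{eq:blocks} by $mn^2J$ and let $J\to\infty$. The claim
follows because $\sum_{x\in Q}(1+t(x))^{-1}\le Cn\log n\le Cmn^2$.
\end{proof}

\begin{lemma}\label{lem:IR}
If $\Phi:T\to\ell_2$ is $1$-Lipschitz, then for every vertex $x$,
$$
\E_{\mu_m}\|\Phi(\phi(x))-\Phi(\phi(0))\|^2\le C\log(2+|x|),
$$
where $C$ does not depend on $m$ or $\Phi$.
\end{lemma}

\begin{proof}
By projecting onto a large ball and using Fatou's lemma, we may assume that
$\Phi$ is bounded. It suffices to treat even points of $\Z^2$. They form a
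square lattice, which we identify with $\Z^2$ for the rest of this proof. The
field $X=\Phi\circ\phi$ is stationary on it. Let $S$ be its spectral measure
on $(\R/2\pi\Z)^2$, so that
\begin{equation}\label{eq:spectral}
\E\|X(x)-X(0)\|^2=\int|e^{ip\cdot x}-1|^2\,dS(p).
\end{equation}

Let $(\nu',\nu)$ be $(e_1,e_2)$ or $(e_1-e_2,e_1+e_2)$. Let $S_\nu$ be the
image of $S$ under $p\mapsto q=(p\cdot\nu',p\cdot\nu)$. For a finitely
supported $g:\Z\to\mathbb C$, put $Y_t=\sum_jg(j)X(j\nu'+t\nu)$. The line
$\R\nu'$ is a mirror of $G$, and no edge crosses it. In a symmetric domain the
two sides are therefore independent mirror copies, given the values on the
line. Passing to the limit, the matrix
$(\E\langle Y_t,Y_{-t'}\rangle)_{t,t'\ge0}$ is positive semidefinite. By
Hamburger's theorem the bounded even sequence $\E\langle Y_t,Y_0\rangle$
equals $\int\lambda^{|t|}d\eta(\lambda)$ for a positive measure $\eta$ on
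$[-1,1]$. On $(0,\pi)$, its spectral measure has density
$$
\int_{(-1,1)}\frac{1-\lambda^2}{(1-\lambda)^2+2\lambda(1-\cos q_2)}\,
d\eta(\lambda).
$$
This density, multiplied by $1-\cos q_2$, is nondecreasing in $q_2$. The
functions $|\widehat g|^2$ are dense among nonnegative continuous functions.
So for $\tau>0$ and every Borel set $E\subseteq\{0<q_2<\pi-\tau\}$,
\begin{equation}\label{eq:slide}
\int_E(1-\cos q_2)\,dS_\nu\le\int_{E+(0,\tau)}(1-\cos q_2)\,dS_\nu.
\end{equation}

For $\e\le1/100$ consider
$$
E_1=[-2\e,2\e]\times[\e,2\e],\qquad E_2=[-2\e,2\e]\times[1/4,1/2].
$$
The set $E_2$ contains $c/\e$ disjoint vertical translates of $E_1$. So
\eqref{eq:slide} with $\nu=e_2$ gives $\e S(E_1)\le CS(E_2)$. There are also
$c/\e$ disjoint translates $E_2+(\tau,\tau)$ with $0\le\tau\le1/4$, and
$p\mapsto q$ is injective on their union. So \eqref{eq:slide} with
$\nu=e_1+e_2$ gives
$$
S(E_2)\le C\e\,\E\|X(\nu)-X(0)\|^2\le C\e.
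$$
Thus $S(E_1)\le C$, and by symmetry $S(\e\le\|p\|_\infty\le2\e)\le C$. The
mass of $\{\|p\|_\infty\ge1/100\}$ is bounded by \eqref{eq:spectral} with
$x=e_1,e_2$. Summing \eqref{eq:spectral} over dyadic shells finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
For $u\in T$ let $u=u_0,u_1,\dots,u_l=v$ be the geodesic to $v$, and set
$$
\Phi(u)\eqdef\sum_{j=0}^{l-1}(j+1)^{1/4}\delta_{u_j}\in\ell_2(T).
$$
This map is Lipschitz because $\sum_j((j+1)^{1/4}-j^{1/4})^2<\infty$. For any
$u,u'$, one of the two geodesics has its first $d(u,u')/2$ vertices off the
other one. Hence $\|\Phi(u)-\Phi(u')\|^2\ge c\,d(u,u')^{3/2}$.
Lemmas~\ref{lem:mass} and~\ref{lem:IR}, with Jensen's inequality, give
$\E_{\mu_m}\rho(x)\le C(\log(1/m))^{2/3}$ for all $x$.

Take $m=n^{-3}$. Since $\rho\le Cn$ under $\P_{\Lambda_n}$, the density of
$\P_{\Lambda_n}$ with respect to $\mu_{m,\Lambda_n}$ is at most $C$. The
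theorem follows because $\rho$ is stochastically larger under $\mu_m$ than
under $\mu_{m,\Lambda_n}$.
\end{proof}

\section{Flat cylinders}\label{sec:flat}

\begin{lemma}\label{lem:easy}
There are $\ell,c>0$ such that if $w\ge\ell h$, then with
$\P_{w,h}$-probability at least $c$ no path in $\{\phi\ne v\}$ crosses
$[0,w/10]\times[0,h]$ horizontally.
\end{lemma}

\begin{proof}
Suppose that such a crossing has probability at least $1-\eta$, where $\eta$
is a small absolute constant. Work on the torus $G/w\Z^2$, divided by a grid
into $40\times40$ square cells. Let $N_i$ be the open $3ih$-neighborhood of
the grid. Its complement consists of one square hole in each cell.

Consider a flat pinning with value $u$ and no pins in $N_{i+1}$, and let $u'$
be a neighbor of $u$. On each side of each grid line, take the band at
distance between $(3i+1)h$ and $(3i+2)h$ from it. In these bands take all
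rectangles of length $w/10$ that start at a grid line. By monotonicity and a
union bound, with probability at least $1/2$ they are all crossed lengthwise
in $\{\phi\ne u\}$. The crossings then lie in one component, which contains a
cycle around each hole. With conditional probability $1/k$, its values lie in
the branch of $u'$ at $u$. In that case, exploring $\{\phi\ne u'\}$ from the
pins leaves a flat pinning with value $u'$ and no pins in $N_i$.

Start with the even vertices outside $N_{b+1}$ pinned to $v$, and repeat this
step along a geodesic of length $b$ from $v$ to a vertex $u$. With probability
at least $(2k)^{-b}$, each hole is surrounded by a $u$-circuit within its
cell. Then a $u$-path runs the full length of the street between two given
adjacent holes. Choose coordinates in which this street is part of
$\{|y|<t\}$, where $t=3(b+1)h$. The $u$-path crosses $j\ge cw/h$ squares
$Q_i=(x_i,0)+[-t,t]^2$, with the $x_i$ even and $4t$ apart.

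We bound this probability from above. The event is decreasing in $\rho_u$. For
an even vertex $(x,y)$, let $\xi(x,y)$ be the point of $[0,b]$ nearest to
$$
b/2+s\big(|y|-\dist(x,\{x_i\})\big).
$$
Replace each pinned value by the point of the geodesic $[u,v]$ at distance
$\xi$ from $u$. The corners of the $Q_i$ now have $\rho_u=b/2$. It follows
that at the even vertices of the street outside the open squares, $\xi$ is the
least possible value of $\rho_u$. Condition on $\rho_u=\xi$ at all of them;
this forces their values to lie on $[u,v]$. Both operations make the event
more likely.

The squares are now independent. The law in $Q_i$ is invariant under a
diagonal reflection combined with an automorphism of $T$ that reverses
$[u,v]$. A horizontal $u$-crossing of $Q_i$ excludes a vertical $v$-crossing,
so it has probability at most $1/2$. Thus $(2k)^{-b}\le2^{-j}$, which is false
when $\ell$ is large.
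\end{proof}

We need the following special case of the finite-volume theorem of
K\"ohler-Schindler and Tassion~\cite[Theorem~2]{KT}.

\begin{theorem}[\cite{KT}]\label{thm:KT}
Consider a planar lattice that is invariant under the symmetries of a square
lattice, and let $B_n$ be the box of side $2n$ in that square lattice. Suppose
that to each box $B$ is assigned a positively associated bond percolation
measure $\mathbb Q_B$, compatibly with these symmetries, and that
$\mathbb Q_B$ dominates $\mathbb Q_{B'}$ when $B\subseteq B'$. For every
integer $\lambda\ge2$ there are $\lambda'\ge\lambda$ and an increasing
homeomorphism $\psi$ of $[0,1]$ such that, for the centered
$2\lambda n\times2n$ rectangle,
$$
\mathbb Q_{B_{\lambda n}}(\text{it is crossed the long way})\ge
\psi\big(\mathbb Q_{B_{\lambda'n}}(\text{it is crossed the short way})\big).
$$
\end{theorem}

The proofs in~\cite{KT} are written for the square lattice itself. That they
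apply to other lattices with these symmetries is stated in Comment~1 of that
paper, and we use the theorem in this generality.

\begin{proposition}\label{prop:small}
For $\delta>0$ and $w\ge\ell h$, with $\P_{w,h}$-probability at least
$c(\delta)$ all excursions have diameter at most $\delta w$.
\end{proposition}

\begin{proof}
Declare an edge of the dual of $\Z^2$ open if the closed unit edge that it
crosses contains a vertex with $\phi=v$. Open paths correspond to $v$-paths.
Under the measures $\P_B$ this percolation satisfies the hypotheses of
Theorem~\ref{thm:KT}, relative to the tilted square lattice of even points
of $\Z^2$.

Fix $\lambda\ge4$. The short crossing in that theorem has probability at least
$c(\lambda)$. Otherwise $\{\phi\ne v\}$ would cross the rectangle the long way
with probability close to $1$. A bounded number of translated and rotated
copies of this event, in a cylinder of height $C\lambda'n$ and circumference
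about $C\ell\lambda' n$, would then contradict Lemma~\ref{lem:easy}. So the
long crossing also has probability at least $c(\lambda)$. Take $\lambda$ large
in terms of $\delta$, and use FKG to build a grid of $v$-paths. We find that
for any flat planar domain of diameter at most $2w$, with probability at least
$c(\delta)$ all excursions have diameter at most $\delta w$.

On the cylinder, explore $\{\phi\ne v\}$ from the line $x=w/2$. By
Lemma~\ref{lem:easy} and FKG, with probability at least $c$ the exploration
avoids $\{|x|\le w/4\}$. What remains is a flat planar domain. So with
probability at least $c(\delta)$ no excursion of diameter greater than
$\delta w$ meets $\{|x|\le w/4\}$. Intersect this event with its translate by
$w/2$, using FKG.
\end{proof}

\section{Corridors}\label{sec:corr}

A {\bf corridor} is a Jordan domain $K$ made of diamonds, whose boundary is
divided at four face centers into four arcs. Two opposite arcs, the {\bf
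walls}, contain only even vertices. The other two, the {\bf ends}, contain
only odd vertices. Give the graph of the edges of $K$ the two-valued pinning
of its boundary. We call $K$ {\bf narrow} if, with probability at least $1/2$,
no path in $\{\phi\ne v\}$ joins the ends. A {\bf traversal} is a curve from
one end to the other whose interior lies in $K$.

\begin{lemma}\label{lem:cross}
Let $\sigma$ be a symmetry of $G$ that exchanges parities. Let $\Omega$ be a
union of components of $K\cap\sigma K$ whose closure avoids the ends of $K$
and their images under $\sigma$. If $P\cap\sigma P'\cap\Omega\ne\emptyset$ for
all traversals $P,P'$ of $K$, then $K$ is narrow.
\end{lemma}

\begin{proof}
The graphs of $K$ and $\sigma K$, with their boundaries pinned, satisfy the
hypotheses of Lemma~\ref{lem:glue} along the edges of $\Omega$. In the
resulting coupling, the events that $\cC$ traverses $K$ and that $\cC'$
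traverses $\sigma K$ are disjoint. They have the same probability.
\end{proof}

In this section a {\bf mirror} is a horizontal or vertical line with a
half-integer coordinate. Reflection in a mirror exchanges parities. A {\bf
section} of $K$ is a component of its intersection with a mirror. A section is
{\bf essential} if its endpoints lie on different walls and not on the ends.

\begin{lemma}\label{lem:Z}
If some mirror contains three essential sections of $K$, then $K$ is narrow.
\end{lemma}

\begin{proof}
Let $\sigma$ be the reflection in this mirror. Order the three sections
$S_1,S_2,S_3$ from one end of $K$ to the other. Let $\Omega$ be the component
of $K\cap\sigma K$ containing $S_2$, so that $\sigma\Omega=\Omega$.

The set $\Omega$ meets the mirror only in $S_2$. Otherwise it would contain an
arc from $S_2$ to another section, with interior off the mirror. This arc and
its reflection would form a closed curve in $K$ that crosses $S_2$ exactly
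once, although $S_2$ separates $K$. Thus $\Omega$ lies between $S_1$ and
$S_3$. Its closure avoids the ends of $K$, and by symmetry their images.

The intersection number modulo $2$ of $P$ and $\sigma P'$ within $\Omega$ is
invariant under homotopies of traversals. Indeed, $\Omega$ is open and closed
in $K\cap\sigma K$ and is at a positive distance from the ends, so no
intersection point can enter or leave it. All traversals are homotopic, so we
may compute this number with $P'=P$ in general position. Then $\sigma$ acts on
$P\cap\sigma P\cap\Omega$. Its fixed points are the crossings of $S_2$ by $P$,
and there are an odd number of them. The intersection number is therefore odd,
and Lemma~\ref{lem:cross} applies.
\end{proof}

\begin{lemma}\label{lem:three}
There is $\e>0$ with the following property for all large integers $r$. Let
$K^*$ be a corridor of area at most $\e r^2$, with one end in $\{y<-1\}$ and
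the other in $\{y>r+1\}$. Let $K_-,K,K_+$ be disjoint corridors inside $K^*$,
listed from left to right, each having one end in each end of $K^*$. Then one
of the three is narrow.
\end{lemma}

\begin{proof}
Assume that $K_-$ and $K_+$ are not narrow. Among the simple paths of edges of
$K_-$ that join its ends, consider those with the fewest vertical unit edges
in $\{0\le y\le r\}$. Among these, let $\pi_-$ have the fewest horizontal unit
edges in $\{0<y<r\}$. Every face whose center is on a section lies in
$\overline{K_-}$. So the two lattice segments that run alongside a section are
available as shortcuts.

It follows that $\pi_-$ crosses each horizontal section in the strip at most
once. Each section that it crosses is then essential. By Lemma~\ref{lem:Z} and
parity, $\pi_-$ crosses each horizontal mirror in the strip exactly once.

Now let $S$ be a vertical section crossed by $\pi_-$ in $\{0<y<r\}$. It cannot
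meet the section crossed by $\pi_-$ at height $1/2$. If it did, we could move
along height $0$ and then up the far side of $S$, saving a horizontal edge.
The same holds at height $r-1/2$. So $S$ lies between these two sections and
ends on the walls. By minimality it is crossed only once, so it is essential.
By Lemma~\ref{lem:Z}, the part of $\pi_-$ in the open strip crosses each
vertical mirror at most twice. Hence it changes horizontal direction at most
twice: among four consecutive monotone runs, some mirror crossed by the
shorter middle run would be crossed three times.

Define $\pi_+$ in the same way. There is a substrip of height $r/6$ in which
both paths are monotone in both coordinates. The region between them lies in
$K^*$. So this substrip contains half-integer heights $y_1,y_2$, with
$y_2-y_1\ge r/20$, at which the paths are within $\Delta=C\e r$ of each other.
Let $U$ be the open region between the paths and between these heights. Call
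its sides at heights $y_1,y_2$ the short sides. Then $K$ meets $\partial U$
only in the short sides, and every traversal of $K$ contains a curve in
$\overline U$ that joins them.

Let $\lambda$ be the part of $\pi_-$ between heights $y_1$ and $y_2$. Let
$D\ge r/20$ be the distance between its endpoints, and let $\iota$ be a
quarter turn about the origin. Restrict the map
$(t,t')\mapsto\lambda(t)-\iota\lambda(t')$ to the boundary of the parameter
square, and let $I(z)$ be the winding number of this loop around $z$. The loop
consists of four monotone arcs, so $|I|\le4$. Its signed area is $\pm D^2$.
Therefore $\{I\ne0\}$ has area at least $D^2/4$.

Call $z$ bad if a short side of one of $U$ and $\iota U+z$ is within distance
$3$ of the other region. The perimeter of $U$ is at most $CD$, so the bad set
has area at most $C\e r^2+C(\Delta+3)D$. This is less than $D^2/4$ if $\e$ is
small and $r$ is large. Choose $z$ that is not bad and has $I(z)\ne0$. Choose
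an odd point $z'\in\Z^2$ with $|z-z'|\le1$, and put $\sigma x=\iota x+z'$. The
short sides of each of $U,\sigma U$ avoid the closure of the other, and
$I(z')\ne0$.

By homotopy invariance of the winding number, every curve joining the short
sides in $\overline U$ meets every such curve in $\sigma\overline U$. Moreover,
$\Omega=K\cap U\cap\sigma(K\cap U)$ is open and closed in $K\cap\sigma K$, and
its closure avoids all four ends. By Lemma~\ref{lem:cross}, $K$ is narrow.
\end{proof}

\begin{proposition}\label{prop:few}
Consider a two-valued pinning of $G_w$ with no pins in the band
$\{0\le y\le7r\}$, where $w\le Lr$. Let $\mathcal E$ be the event that each of
$\{r\le y\le2r\}$ and $\{5r\le y\le6r\}$ contains a winding radial circuit on
which $\rho_v=1$. Let $\mathcal F_M$ be the event that at least $M$ components
of the restriction of $\{\phi\ne v\}$ to the band cross it vertically. Then
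$\P(\mathcal E\cap\mathcal F_M)\le C(L)/M$.
\end{proposition}

\begin{proof}
Condition on $\mathcal E$, on the lowest circuit in the first band, on the
highest circuit in the second, and on $\rho_v$ outside the annulus
$\mathcal A$ between them. In the graph of the edges of $\mathcal A$, let
$C_1,\dots,C_N$ be the components of $\{\phi\ne v\}$ that meet both circuits,
in cyclic order. On $\mathcal F_M$ we have $N\ge M$. So it suffices to show
that $\E N\le C(L)$.

Take two such components $C,C'$, and form $\widehat C,\widehat{C'}$ inside
$\mathcal A$. Let $K(C,C')$ be the component of
$\mathcal A\smallsetminus(\widehat C\cup\widehat{C'})$ that borders both
circuits and has $C$ on its left, if there is one. The union of $\widehat C$,
$\widehat{C'}$ and the outside of $\mathcal A$ has connected interior. Hence
$K(C,C')$ lifts to a Jordan domain. It is a corridor, with its walls on
$\partial\widehat C,\partial\widehat{C'}$ and its ends on the circuits. It
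exists whenever some $C_i$ lies between $C$ and $C'$.

Let $X$ be the number of ordered pairs whose corridor exists and is narrow.
Condition on the event that two given sets $C,C'$ are among the $C_i$, and on
$\rho_v$ outside $K(C,C')$. If this corridor is narrow, Lemma~\ref{lem:fkg}(3)
shows that with probability at least $1/2$ no $C_i$ lies in it. In that case
$C'$ is the successor of $C$. Summing over $C,C'$ gives
\begin{equation}\label{eq:pairs}
\E X\le2\,\E N.
\end{equation}

Suppose that $N\ge N_0$, where $N_0=N_0(L)$ is large, and let $2\le g\le19$.
The areas of the corridors $K(C_i,C_{i+3g})$ sum to at most $21gLr^2$. So at
least $N/2$ of them have area at most $\e r^2$. Apply Lemma~\ref{lem:three} to
each of these, with the strip $\{3r\le y\le4r\}$. It follows that at least
$N/6$ of the corridors $K(C_i,C_{i+g})$ are narrow. There are $18$ values of
$g$, so $X\ge3N$. Thus $X\ge3(N-N_0)$ in all cases, and \eqref{eq:pairs} gives
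$\E N\le3N_0$.
\end{proof}

\section{Pushing}\label{sec:push}

Let $v_0,\dots,v_j$ be a geodesic in $T$, with $j\ge 1$. Let $\P^j_{w,h}$ be
the measure on $G_w$ with pins $v_0$ in $\{y\le0\}$ and pins $v_j$ in
$\{y\ge h\}$, placed at all vertices of the appropriate parities. Extending
the earlier notation, let $\cC$ be the union of the components of
$\{\phi\ne v_0\}$ that contain a pin.

\begin{proposition}\label{prop:push}
If $\delta w\le h\le w/(3\ell)$, then
$\P^j_{w,h}\big(\cC\subseteq\{y\ge h-\delta w\}\big)\ge c(j,\delta)$.
\end{proposition}

\begin{proof}
We use induction on $j$, and may assume that $v_0=v$ and $v_1=v'$. Choose an
odd integer $r$ with $12r\le h\le13r$. It suffices to prove that
\begin{equation}\label{eq:step}
\P^j_{w,h}\big(\cC\subseteq\{y>r\}\big)\ge c(j,\delta).
\end{equation}
Indeed, on this event, exploring $\{\phi\ne v\}$ from $\{y\le r\}$ leaves a
measure that is dominated by the one for height $h-r$. The proposition follows
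after $O(\log(1/\delta))$ repetitions.

Suppose that the probability in \eqref{eq:step} tends to $0$ along a sequence
of cylinders. Fix $M$. On each boundary circle of the band
$\mathcal B=\{r\le y\le8r\}$, choose $2M$ disjoint arcs of length about
$w/(4M)$, in the same horizontal positions on both circles. For each arc,
consider the increasing event that $\cC$ contains a crossing of $\mathcal B$
that meets this circle only in that arc. The union of $O(M)$ even translates
of this event has probability tending to $1$. By FKG, applied to the
complements, so does the event itself. Hence the intersection $\mathcal G$ of
these $4M$ events has probability tending to $1$.

We claim that there are two-valued pinnings $\mathcal D$ with the following
properties:
\begin{itemize}
\item the even pins are the even vertices of $\{y\le0\}$;
\item the odd pins form a set $B\subseteq\{y\ge10r\}$ that contains all odd
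vertices of $\{y\ge h\}$;
\item $\P_{\mathcal D}(\mathcal G)\to1$.
\end{itemize}
For $j=1$ take the original pinning. For $j\ge2$, exploring $\{\phi\ne v'\}$
from the bottom pins leaves a measure under which $\rho_{v'}$ is dominated by
its law under $\P^{j-1}_{w,h}$. By induction, with probability at least
$c(j,\delta)$ the components of $\{\phi\ne v'\}$ that contain top pins lie in
$\{y\ge9h/10\}$. Return to the original measure and explore only these
components. On the above event, the resulting pinning has the first two
properties. By averaging, some outcome has the third as well.

Let $\sigma$ be the reflection in the line $y=9r/2$. It preserves $\mathcal B$
and exchanges parities. Let $\Sigma$ be the two-valued pinning of
$B\cup\sigma B$. Since $\sigma B\subseteq\{y\le0\}$, the pinning $\mathcal D$
is obtained from $\Sigma$ by adding even pins. So $\P_\Sigma(\mathcal G)\to1$.
By symmetry, the same holds for the event defined with $\cC'$ in place of
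$\cC$. When both events occur, $\mathcal B$ has $2M$ crossings that lie
alternately in $\cC$ and in $\cC'$. Thus $\P_\Sigma(\mathcal F_M)\to1$, where
the events of Proposition~\ref{prop:few} are taken in the band $\mathcal B$.

On the other hand, $\P_\Sigma(\mathcal E)\ge c(\delta)$. To see this, take a
winding radial circuit through odd vertices just below height $9r-h$. We have
$\rho_v=1$ on it. Apply Lemma~\ref{lem:fkg}(3) above this circuit, and then
remove the even pins. Both steps make the decreasing event $\mathcal E$ less
likely. The result is a flat pinning with value $v'$, inside a cylinder of
height $2h$. By Proposition~\ref{prop:small}, with probability at least
$c(\delta)$ it has winding $v'$-circuits in the two required bands.

Proposition~\ref{prop:few} now gives $c(\delta)\le C(\delta)/M$. This is false
for large $M$.
\end{proof}

We will use the following consequence of FKG several times. Consider a flat
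pinning, and a closed curve of length at most $Ln$ with no pins within
distance $2Rn$. Place translates of the event defining $a(n)$ along the curve,
at spacing about $n/2$. The filled cycles overlap consecutively. So with
probability at least $a(n)^{CL}$, a single excursion contains a closed walk
homotopic to the curve within its $10n$-neighborhood. We call this {\bf
chaining}, and apply it only to horizontal circles and to squares of side
greater than $100n$.

\begin{lemma}\label{lem:thin}
There are constants $A_0$ and $\ell_1\ge 4R+14\ell$ such that for
$w=\ell_1N$ and every sufficiently small $\delta>0$,
$$
\P_{w,\delta w}\big(\{\rho_v\ge b\}\text{ contains a winding cycle}\big)
\ge c(\delta)\,a(N)^{A_0}.
$$
\end{lemma}

\begin{proof}
Let $v=v_0,\dots,v_{4b}=u$ be a geodesic. Put $H=6R(8b+1)N$, and take $\ell_1$
to be a large multiple of $80$ with $w\ge3\ell H$. Under $\P_{w,H}$, divide
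the cylinder into $8b+1$ bands of height $6RN$. By chaining and
Lemma~\ref{lem:fkg}(1), with probability at least $c\,a(N)^C$ the top and
bottom bands contain winding cycles with values in the branch of $v_1$.
Exploring $\{\phi\ne v_1\}$ from the pins then leaves a flat pinning with
value $v_1$ and no pins in the other bands. Repeat this $4b$ times. We find
that a winding $u$-circuit exists with probability at least $c\,a(N)^{A_0}$.

Condition on the lowest such circuit. Above it, $\rho_u$ is dominated by its
law under $\P^{4b}_{w,H}$, taken for the reversed geodesic. By
Proposition~\ref{prop:push}, with total probability at least
$c(\delta)a(N)^{A_0}$ there is a winding $u$-circuit in the layer
$\{y\ge H-\delta w/2\}$. This circuit and its companion belong to one
component of $\{\phi\ne v_{2b}\}$, and that component has no pins.

Fix an involution of $T$ that fixes $v_{2b}$ and exchanges $u$ with $v$.
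Applying it to all components of $\{\phi\ne v_{2b}\}$ without pins preserves
$\P_{w,H}$. It turns our circuit into a $v$-circuit. Above this lies a winding
$v_{2b}$-circuit, which bounds the component. On the companion of the latter
circuit we have $\rho_v\ge b$.

So, with the same lower bound on the probability, there is a winding cycle in
$\{\rho_v\ge b\}$ above the lowest winding $v$-circuit in the layer. Condition
on that lowest circuit. The domain above it is flat and has height at most
$\delta w$, so the lemma follows by monotonicity.
\end{proof}

\section{Proofs of Theorem~\ref{thm:renorm} and Theorem~\ref{thm:main}}
\label{sec:renorm}

\begin{proof}[Proof of Theorem~\ref{thm:renorm}]
Let $w=\ell_1Mn$, and pin the even vertices of $G_w$ outside $\{|y|<7n\}$ to
$v$. Choose even points $z_1,\dots,z_M$ of $\Z^2$ on the circle $y=0$, at
mutual distances at least $3Rn$. Let $v=v_0,\dots,v_b=u$ be a geodesic. Put
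$D_i=(z_i+\Lambda_{Rn})\cap\{|y|<7n\}$. Let $\mathcal H$ be the event that,
for every $i$, some component of $\{\phi\ne u\}$ lies inside $D_i$ and
contains a cycle in $z_i+\Lambda_{4n}$ that surrounds $z_i+\Lambda_n$.
Exploring $\{\phi\ne u\}$ from the complement of $\bigcup_iD_i$ and using
monotonicity gives
\begin{equation}\label{eq:upper}
\P(\mathcal H)\le a(n)^M.
\end{equation}

We now bound $\P(\mathcal H)$ from below. By Proposition~\ref{prop:small},
with probability at least $c(M)$ each annulus
$z_i+(\Lambda_{3n}\smallsetminus\Lambda_{2n})$ contains a surrounding
$v$-circuit. Condition on the innermost ones. For the law outside them, we may
regard the even vertices on and inside them as pinned to $v$. Call these the
inner pins.

By Lemma~\ref{lem:thin} and Lemma~\ref{lem:fkg}, with conditional probability
at least $c(M)a(Mn)^{2A_0}$ both bands $\{5n<\pm y<6n\}$ contain winding
cycles whose values lie in the subtree of $u$, when $T$ is rooted at $v$. On
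this event, the exploration of $\{\phi\ne u\}$ from $\{|y|\ge6n\}$ misses the
inner pins. It leaves us in the case $j=0$ of the following situation.

\smallskip
\noindent$(*_j)$ {\em The inner pins have the value $v_j$, and each is within
horizontal distance $20(j+1)n$ of some $z_i$. All other pins have the value
$u$, and they include the even vertices of $\{|y|\ge6n\}$.}
\smallskip

Suppose that $(*_j)$ holds and $j<b$. We claim that, with probability at least
$4^{-M}$, exploring $\{\phi\ne v_{j+1}\}$ from the inner pins leads to
$(*_{j+1})$.

To estimate this probability, first explore $\{\phi\ne v_{j+1}\}$ from the
other pins; if $j+1=b$ there is nothing to explore. The pinning is then
two-valued, with values $v_j$ and $v_{j+1}$. Take two periodic horizontal
radial circuits within distance $1$ of $y=\pm7n$, through vertices of the
parity of $v_{j+1}$. Remove the pins with value $v_{j+1}$ between them. This
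can only enlarge the components of $\{\phi\ne v_{j+1}\}$ that contain inner
pins.

Lay a copy of this band across it by a quarter turn about a face center near
$y=0$. Such a turn exchanges parities, and the overlap is approximately a
square of side $14n$. If the overlap contains no inner pins,
Lemma~\ref{lem:glue} applies. A horizontal and a vertical crossing of the
overlap must meet. So the components containing inner pins cross the overlap
horizontally with probability at most $1/2$. Use one such overlap on each side
of each $z_i$, at horizontal distance between $20(j+1)n+n$ and $20(j+2)n-n$.
By FKG, with probability at least $4^{-M}$ none of them is crossed. This
proves the claim.

When $(*_b)$ is reached, the component of $\{\phi\ne u\}$ that contains the
$i$th original $v$-circuit lies in $D_i$. It contains the companion of that
circuit, so $\mathcal H$ occurs. Hence
$\P(\mathcal H)\ge c(M)a(Mn)^{2A_0}$. Together with \eqref{eq:upper}, this
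proves the theorem with $A=2A_0$.
\end{proof}

\begin{lemma}\label{lem:liminf}
$\liminf_{n\to\infty}a(n)=0$.
\end{lemma}

\begin{proof}
Suppose that $a(n)\ge c$ for all large $n$. Define
$$
f(r)\eqdef\min_{z\in\Z^2}\E_{z+\Lambda_r}\rho_v(z).
$$
By chaining, a flat annulus $z+(\Lambda_{2t}\smallsetminus\Lambda_t)$ contains
a surrounding cycle in $\{\phi\ne v\}$ with probability bounded away from $0$.
Let $N$ be large, $\sqrt N\le r\le N$, and $r'=r/(\log N)^{C_1}$ with $C_1$ a
large constant. Compare $z+\Lambda_r$ with a family of separated flat annuli,
which are independent. With probability at least $1-1/\log N$, some excursion
contains a cycle that surrounds $z+\Lambda_{2r'}$.

Let $D$ be the outermost such excursion, together with everything that it
encloses. The event $\{D=D_0\}$ is the intersection of two events. The first
depends on $\rho_v$ outside $D_0$, and forces the value $v$ at all outside
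neighbors of $D_0$. The second is the increasing event that $\rho_v\ge1$ on
the outer boundary of $D_0$, which is connected.

Let $\P'$ be the measure on $D_0$ in which the vertices that have an outside
neighbor are pinned to $v'$. By the above description, the law of
$\rho_v|_{D_0}$ given $D=D_0$ is its law under $\P'$ conditioned on an
increasing event. By FKG,
$$
\E\big(\rho_v(z)\mid D=D_0\big)\ge\E'\rho_v(z).
$$
Under $\P'$, given $\rho_{v'}(z)>0$, the value $\phi(z)$ lies in the branch of
$v$ at $v'$ with probability $1/k$. Therefore
$$
\E'\rho_v(z)\ge\E'\rho_{v'}(z)+\frac{k-2}k\ge f(r')+\frac13.
$$
We obtain $f(r)\ge(1-1/\log N)(f(r')+1/3)$. Iterating gives
$f(N)\ge c\log N/\log\log N$, which contradicts Theorem~\ref{thm:slow}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\theta<\theta'<1$, and choose $M$ with $M/(2A)\ge M^{\theta'}$. Constants
may now depend on $\theta'$. By Theorem~\ref{thm:renorm}, we have
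$a(Mn)\le a(n)^{M/(2A)}$ whenever $n$ is large and $a(n)$ is small.
Lemma~\ref{lem:liminf} supplies a starting scale $n_0$. Hence
\begin{equation}\label{eq:decay}
a(n)\le\exp(-cn^{\theta'})\qquad\text{for }n=M^jn_0,\ j\ge0.
\end{equation}

Let $q(N)$ be the $\P_{\Lambda_N}$-probability that some excursion has
diameter at least $N/10$. Up to a rotation, there are even points
$x,y\in\Z^2$, whose abscissas differ by some $t\in[N/20,3N]$, that are
connected in $\{\phi\ne v\}$ with probability at least $cq(N)/N^4$. Reflect in
the vertical line through $y$ and use FKG. Under $\P_{x+\Lambda_{10N}}$, the
points $x$ and $x+2te_1$ are then connected with probability at least
$(cq(N)/N^4)^2$.

Choose $n=M^jn_0\in[100N,100MN]$. Concatenate $O(M)$ translated and rotated
copies of this connection around a square of side about $4n$. The resulting
closed walk lies in $\Lambda_{4n}$ and surrounds $\Lambda_n$. Thus
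$(cq(N)/N^4)^{CM}\le a(n)$, and \eqref{eq:decay} gives
$$
q(N)\le C\exp(-cN^{\theta'}).
$$

Finally, let $\Lambda$ and $x$ be arbitrary. After an even translation we may
assume that $x\in\Lambda_2$. Put $N_i=2^ir/10$, and choose $J$ with
$\Lambda\subseteq\Lambda_{N_J}$. For $i=J,J-1,\dots,1$ in turn, explore
$\{\phi\ne v\}$ from the complement of $\Lambda_{N_{i-1}}$. Before step $i$,
the remaining domain is flat and lies in $\Lambda_{N_i}$. So step $i$ reveals
the excursion of $x$ with probability at most $q(N_i)$. If no step reveals it,
then it lies in $\Lambda_{N_0}$ and has diameter less than $r$. Since
$\sum_iq(N_i)\le Ce^{-r^\theta}$, the first assertion follows.

If $\rho_v(x)=j$, the excursion of $x$ contains the graph ball of radius $j-1$
around $x$. This gives the assertion on moments.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} M.~Aizenman and H.~Duminil-Copin. Marginal triviality of the
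scaling limits of critical 4D Ising and $\phi^4_4$ models. {\em Ann. of
Math.} 194, 2021.

\bibitem{BHM} I.~Benjamini, O.~H\"aggstr\"om, and E.~Mossel. On random graph
homomorphisms into $\Z$. {\em J. Combin. Theory Ser. B} 78, 2000.

\bibitem{Bou} J.~Bourgain. The metrical interpretation of superreflexivity in
Banach spaces. {\em Israel J. Math.} 56, 1986.

\bibitem{CPST} N.~Chandgotia, R.~Peled, S.~Sheffield, and M.~Tassy.
Delocalization of uniform graph homomorphisms from $\Z^2$ to $\Z$.
arXiv:1810.10124.

\bibitem{DHLRR} H.~Duminil-Copin, M.~Harel, B.~Laslier, A.~Raoufi, and G.~Ray.
Logarithmic variance for the height function of square-ice. arXiv:1911.00092.

\bibitem{DPSS} H.~Duminil-Copin, R.~Peled, W.~Samotij, and Y.~Spinka.
Exponential decay of loop lengths in the loop $O(n)$ model with large $n$.
{\em Comm. Math. Phys.} 349, 2017.

\bibitem{DST} H.~Duminil-Copin, V.~Sidoravicius, and V.~Tassion. Continuity of
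the phase transition for planar random-cluster and Potts models with
$1\le q\le4$. {\em Comm. Math. Phys.} 349, 2017.

\bibitem{DT} H.~Duminil-Copin and V.~Tassion. Renormalization of crossing
probabilities in the planar random-cluster model. arXiv:1901.08294.

\bibitem{FKG} C.~M. Fortuin, P.~W. Kasteleyn, and J.~Ginibre. Correlation
inequalities on some partially ordered sets. {\em Comm. Math. Phys.} 22, 1971.

\bibitem{FSS} J.~Fr\"ohlich, B.~Simon, and T.~Spencer. Infrared bounds, phase
transitions and continuous symmetry breaking. {\em Comm. Math. Phys.} 50, 1976.

\bibitem{FS} J.~Fr\"ohlich and T.~Spencer. The Kosterlitz--Thouless transition
in two-dimensional abelian spin systems and the Coulomb gas. {\em Comm. Math.
Phys.} 81, 1981.

\bibitem{GM} A.~Glazman and I.~Manolescu. Uniform Lipschitz functions on the
triangular lattice have logarithmic variations. arXiv:1810.05592.

\bibitem{GK} E.~Guentner and J.~Kaminker. Exactness and uniform embeddability
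of discrete groups. {\em J. London Math. Soc.} 70, 2004.

\bibitem{Hol} R.~Holley. Remarks on the FKG inequalities. {\em Comm. Math.
Phys.} 36, 1974.

\bibitem{Kar} A.~M. Karrila. Logarithmic delocalization of random Lipschitz
functions on honeycomb and other lattices. arXiv:2309.14895.

\bibitem{KT} L.~K\"ohler-Schindler and V.~Tassion. Crossing probabilities for
planar percolation. {\em Duke Math. J.} 172, 2023. Numbering as in
arXiv:2011.04618.

\bibitem{Lam} P.~Lammers. A dichotomy theory for the height functions of the
BKT transition. arXiv:2211.14365.

\bibitem{LT} P.~Lammers and M.~Tassy. Macroscopic behavior of Lipschitz random
surfaces. {\em Probab. Math. Phys.} 5, 2024.

\bibitem{Lis} M.~Lis. Spins, percolation and height functions. {\em Electron.
J. Probab.} 27, 2022.

\bibitem{MT} G.~Menz and M.~Tassy. A variational principle for a
non-integrable model. {\em Probab. Theory Related Fields} 177, 2020.

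\bibitem{Nie} B.~Nienhuis. Exact critical point and critical exponents of
$O(n)$ models in two dimensions. {\em Phys. Rev. Lett.} 49, 1982.

\bibitem{OAI} OpenAI. The Gaussian free field limit of integer Lipschitz
heights with two-arc boundary data. Preprint, 2026,
\url{github.com/openai/math}.

\bibitem{PS} R.~Peled and Y.~Spinka. Lectures on the spin and loop $O(n)$
models. In {\em Sojourns in Probability Theory and Statistical Physics I}.
Springer, 2019.

\end{thebibliography}
\end{document}
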